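\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qab}{\mathbb{Q}^{\mathrm{ab}}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\KK}{\mathcal{K}}
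\newcommand{\ba}{\mathbf{a}}

\title{Galois conjugates of GKZ monodromy\\ and Siegel's problem in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the monodromy of a GKZ system with rational parameter along an algebraic curve. If the curve runs into the centre of a basis of $\Gamma$-series, we prove that the signature of every irreducible constituent is invariant under $\Gal(\Qb/\Qab)$. If the boundary values at some point of the curve are Euler integrals of dimension at most $D$, this group changes the Hodge length of a constituent by at most $2D$. We deduce that Siegel's problems for $G$-functions and for $E$-functions have negative answers even when $\Gamma$-series in arbitrarily many variables are admitted. For $G$-functions, we may also admit series built on Euler integrals of any bounded dimension.
\end{abstract}

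\section{Introduction}

Gelfand, Kapranov and Zelevinsky unified the classical hypergeometric functions by attaching a system of differential equations to an $n\times N$ integer matrix $A=(a_{ij})$ and a vector $c\in\C^n$ (\cite{GKZ1}, \cite{GKZ2}):
\begin{equation}
M_A(c):\quad
\begin{cases}
\bigl(\sum_{j}a_{ij}z_j\partial_j+c_i\bigr)f=0&(i=1,\dots,n),\\
(\partial^u-\partial^v)f=0&(u,v\in\Z_{\geq0}^N,\ Au=Av).
\end{cases}
\end{equation}
We call $A$ \emph{homogeneous} if a linear form on $\Q^n$ takes the value $1$ on all its columns. In this case every regular triangulation of $A$ gives a basis of solutions consisting of $\Gamma$-series, with logarithms if $c$ is special (\cite{SST}). These series are centred at a torus-fixed point of the toric variety of the secondary fan.

The global analysis of GKZ systems asks what these series become under analytic continuation. Connection formulas were obtained by Saito and Takayama \cite{ST} and by Beukers \cite{Be} for particular classes of matrices, and by Matsubara-Heo \cite{MH} for all homogeneous $A$. The method of \cite{MH} rebuilds a solution, as a series, from its boundary value, which solves a system with fewer columns. The resulting matrices are trigonometric in $c$. This suggests that, for rational $c$, the monodromy of $\Gamma$-series is governed by roots of unity. We ask what this means for the reach of the theory: \emph{which functions of one variable can be expressed through $\Gamma$-series, if there is no limit on the number of variables?}

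Let us recall what is known for series in one variable. Siegel asked whether every $E$-function is a polynomial in hypergeometric $E$-functions, and Fischler and Rivoal \cite{FR} posed the analogue for $G$-functions, allowing algebraic substitutions that vanish at the origin. Fres\'an and Jossen \cite{FJ} answered the first question in the negative. Fres\'an, Lam and Qin \cite{FLQ} did the same for the second, after Krammer's counterexample \cite{Kr} to a conjecture of Dwork and the partial results of \cite{DR}. Both proofs use the classification of the Galois groups of hypergeometric equations in one variable. The counterexample of \cite{FJ} comes from $\int e^{-x(y^4-y^2+y)}dy$, so it is itself a GKZ function, with $A=(1\ 2\ 4)$.

Two difficulties arise in several variables. The restriction of $M_A(c)$ to a curve may split, and there is no classification of the constituents which occur. Moreover, these constituents need not be defined over a cyclotomic field (Example \ref{exa:FD}), so the trace field criterion of \cite{FLQ} does not carry over.

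In this paper, we find a constraint which all the constituents satisfy. It is expressed in terms of the \emph{depth} of a curve (Definition \ref{dfn:depth}). A curve has depth $0$ when one of its branches tends to the centre of a basis of $\Gamma$-series. It has depth at most $D$ when, along one of its branches, the boundary values are nonsingular Euler integrals of dimension at most $D$. In one variable, every nonconstant algebraic substitution has depth $0$. Each irreducible constituent $\WW$ of the monodromy along the curve carries a complex variation of Hodge structure, of some length $\ell(\WW)$. We prove in Theorem \ref{thm:mono} that
\begin{equation}\label{eqn:key}
|\ell(\WW)-\ell(\WW^\sigma)|\leq 2D\qquad\text{for all }\sigma\in\Gal(\Qb/\Qab).
\end{equation}
The bound does not depend on the number of variables, on the rank, or on the rational parameter $c$, which may be resonant.

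The main result is Theorem \ref{thm:main}. For every $D$, it gives a $G$-function which cannot be obtained from GKZ functions along curves of depth at most $D$ by algebraic operations, differentiation, integration and exponentiation. For $D=0$, the same conclusion holds for the uniformizing equation of any arithmetic Fuchsian group with non-abelian invariant trace field (Corollary \ref{cor:fuchs}). We also treat Siegel's original problem. Theorem \ref{thm:E} gives an $E$-function outside the field generated by the restrictions to lines of all confluent GKZ functions that are simplicial at infinity. This field contains the hypergeometric $E$-functions and the counterexample of \cite{FJ}.

Some hypothesis such as a bound on the depth is needed: by the multinomial theorem, every diagonal of a rational function is a combination of specializations of hypergeometric series. We do not decide whether one $G$-function works for all $D$ at once, and we do not treat irrational parameters. Several ingredients are borrowed. The reduction to a single adjoint representation and the use of the Fourier transform follow \cite{FJ} and \cite{FLQ}. Shimura curves were used for such questions in \cite{Kr} and \cite{FLQ}. Limit Hodge structures are computed by the formula of Katz and Stapledon \cite{KS}, and monodromy groups by N.~Katz's method of moments \cite{Ka}.

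The paper has two parts. In \S\ref{sec:2} we study a GKZ system along a curve. We define the depth in \S\ref{subsec:depth}, bound the limit Hodge structure in \S\ref{subsec:width}, and handle resonant parameters in \S\ref{subsec:comp}. In \S\ref{sec:3} we turn to Galois conjugates. We prove (\ref{eqn:key}) in \S\ref{subsec:length} and construct local systems violating it in \S\ref{subsec:constr}. The theorems on $G$-functions and $E$-functions are proved in \S\ref{subsec:G} and \S\ref{subsec:E}.

We use the following notation. The field $\Qab\subset\Qb\subset\C$ is generated by the roots of unity, and $\Sigma=\Gal(\Qb/\Qab)$. A curve $C$ is a smooth connected complex algebraic curve, and $\overline C$ is its smooth compactification. We freely replace $C$ by a dense open subset. The columns $\ba(1),\dots,\ba(N)$ of $A$ are distinct and nonzero, and $N=n$ is allowed. For $I\subset\{1,\dots,N\}$, the matrix $A_I$ consists of the columns indexed by $I$, and
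\[
h_I(y;z)=\sum_{j\in I}z_jy^{\ba(j)},\qquad y\in\TT=(\C^*)^n.
\]
We omit $I$ when it is the whole set, and we identify a face with the set of columns lying on it. The local system of a connection is its sheaf of solutions. A constituent is a composition factor.

\section{GKZ systems along a curve}\label{sec:2}

Whenever we speak of $M_A(c)$, we assume that $\Z A=\Z^n$ and $c\in\Q^n$. Elsewhere the columns need not span. Let $\Delta_A$ be the convex hull of the columns and the origin. Let $X_A\subset(\C^*)^N$ be the Zariski open set of those $z$ for which $h_F(\cdot\,;z)$ has no critical point on $\TT$, for every face $F$ of $\Delta_A$ not containing the origin. For every parameter, $M_A(c)$ is holonomic and is a connection on $X_A$ (\cite[Lemma 3.3, Theorem 3.9]{Ad}).

\subsection{The depth of a curve}\label{subsec:depth}

In this subsection $A$ is homogeneous. For $\omega\in\R^N$, the regular subdivision $S(\omega)$ consists of the nonempty sets $I$, called cells, for which there is a linear form $\nu$ with $\nu(\ba(j))=\omega_j$ for $j\in I$ and $\nu(\ba(j))<\omega_j$ for $j\notin I$.

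A \emph{Cayley partition} of $I$ is a partition $I=I_1\sqcup\dots\sqcup I_m$ into nonempty sets such that, for each $i$, some linear form equals $1$ on the columns in $I_i$ and $0$ on the other columns in $I$. We put
\[
d(I)=\rank A_I-m,
\]
where $m$ is as large as possible. This is the number of integrations in the Euler integral attached to $A_I$ in \cite{GKZ2}. We have $d(I)=0$ if and only if the columns in $I$ are linearly independent. Restricting a Cayley partition shows that $d(I')\leq d(I)$ for $I'\subset I$.

\begin{dfn}\label{dfn:depth}
Let $\varphi:C\to(\C^*)^N$ be a morphism, $P\in\overline C$ a point and $t$ a local coordinate at $P$. Write $\varphi_j=\lambda_jt^{\omega_j}+(\text{higher terms})$ with $\lambda_j\neq0$. We call $P$ \emph{admissible} if $h_I(\cdot\,;\lambda)$ has no critical point on $\TT$ for any $I\in S(\omega)$. The \emph{depth} of $P$ is then $\max_{I\in S(\omega)}d(I)$. We say that $\varphi$ has \emph{depth at most $D$} if it has an admissible point of depth at most $D$.
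\end{dfn}

These notions do not depend on $t$ and are preserved when $C$ is replaced by a finite cover.

\begin{exa}\label{exa:depth}
(1) If $S(\omega)$ is a triangulation, then $P$ is admissible of depth $0$, whatever $\lambda$ is. This holds for all $\omega$ outside finitely many hyperplanes.

(2) If $\ker A=\Z u$, the system has the single variable $z^u$, and a zero of $\varphi^u$ is a point of depth $0$. Thus every function ${}_{p+1}F_p(r(x))$ with rational parameters and nonconstant algebraic $r$ comes, up to an algebraic factor, from a curve of depth $0$.

(3) If $\varphi(P)\in X_A$, then $\omega=0$, and $P$ is admissible of depth $d(\{1,\dots,N\})$. For Lauricella's $F_D$ in any number of variables, every curve meeting $X_A$ therefore has depth at most $1$.
\end{exa}

\begin{lem}\label{lem:perm}
Let $P$ be admissible of depth at most $D$.
\begin{enumerate}
\item[(1)] The same holds for $A_F$ and $(\varphi_j)_{j\in F}$, for each face $F$ of the convex hull of the columns.
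\item[(2)] The same holds if $h$ is replaced by $h(y^e)$ or by $y_0(h(y^e)-1)$, where $e$ is a positive integer and $y_0$ is a new variable.
\item[(3)] A dense open subset of $C$ is mapped into $X_A$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\nu$ define a cell of $S((\omega_j)_{j\in F})$. Take a linear form $\mu$ which vanishes on $F$ and is positive on the other columns. For large $R$, the form $\nu-R\mu$ defines the same set as a cell of $S(\omega)$.

(2) The isogeny $y\mapsto y^e$ changes nothing, so let $e=1$. The new columns are $(1,\ba(j))$ and $(1,0)$, and the last one is independent of the others. Give it the index $0$. The new cells are $I$, $I\cup\{0\}$ and $\{0\}$, with $I\in S(\omega)$. Adding the block $\{0\}$ to a Cayley partition gives $d(I\cup\{0\})\leq d(I)$. A critical point of $y_0h_I$ or of $y_0(h_I-1)$ would give one of $h_I$.

(3) Otherwise some $h_F(\cdot\,;\varphi)$ has a critical point whose coordinates are Puiseux series $y_i=\eta_it^{-\nu_i}+\cdots$ with $\eta_i\neq0$. Let $I\subset F$ be the set on which $\omega_j-\nu(\ba(j))$ is minimal. By homogeneity and the proof of (1), $I$ is a cell. The terms of lowest order in the equations $y_i\,\partial h_F/\partial y_i=0$ show that $\eta$ is a critical point of $h_I(\cdot\,;\lambda)$, a contradiction.
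\end{proof}

\subsection{The width of the limit Hodge structure}\label{subsec:width}

We measure how far a Hodge decomposition is from being defined over $\Qab$. Consider pairs $(V,Y)$, where $V$ is a finite-dimensional $\Qab$-vector space and $Y$ is a semisimple endomorphism of $V_\C=V\otimes_{\Qab}\C$ with integer eigenvalues. Morphisms are $\Qab$-linear maps commuting with $Y$. These pairs form an abelian category in which every object has finite length. We say that $V$ has \emph{width at most $D$} if, on each composition factor of $V$, the eigenvalues of $Y$ lie in an interval of length $D$. This property passes to subobjects, quotients, extensions and duals. If $V$ and $V'$ have widths at most $D$ and $D'$, then $V\otimes V'$ has width at most $D+D'$.

\begin{lem}\label{lem:field}
Let $V\neq0$ have width at most $D$, and let a finite field extension $K$ of $\Qab$ act on the pair $(V,Y)$. For a $\Qab$-embedding $\tau:K\to\C$, let $V_\tau\subset V_\C$ be the subspace on which $K$ acts through $\tau$. Then the largest eigenvalues of $Y$ on the various $V_\tau$ differ by at most $D$. If $D=0$, the spectrum of $Y$ on $V_\tau$, with multiplicities, is independent of $\tau$.
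\end{lem}

\begin{proof}
Take a composition series of $V$ among pairs with an action of $K$. Let $V'$ be one of its factors and $V''\subset V'$ a simple subobject, the action of $K$ being forgotten. Then $V'=\sum_{a\in K^*}aV''$ is a sum of copies of $V''$. Hence the eigenvalues of $Y$ on $V'_\C$ lie in one interval of length $D$. Each $V'_\tau$ has dimension $\dim_KV'>0$, and both assertions follow.
\end{proof}

A rational mixed Hodge structure $H$ gives the pair $V=\gr^WH\otimes\Qab$, where $Y$ acts by $p$ in type $(p,q)$. This functor is exact and compatible with tensor products. We say that a complex variety has width at most $D$ if all its groups $H^j_c(\,\cdot\,,\Q)$ do. This property passes to quotients by finite groups, and it holds for a variety if it holds for each stratum of a stratification. A variety of dimension $d$ has width at most $d$, since its Hodge types satisfy $0\leq p\leq d$.

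\begin{lem}\label{lem:cell}
Let $A$ be homogeneous. For any $I$ and $\lambda$, the hypersurface $Z_I=\{y\in\TT\mid h_I(y;\lambda)=0\}$ has width at most $d(I)$.
\end{lem}

\begin{proof}
The cohomology of a projective Fermat hypersurface is a sum of Tate classes and of one-dimensional eigenspaces for the group of diagonal automorphisms. These eigenspaces are defined over $\Qab$, so the width is $0$. By induction and the long exact sequence, the complement of the coordinate hyperplanes in it has width $0$. The same is then true of the cone $\{\sum u_i^e=0\}$ in a torus.

Put $d=d(I)$, and take the $m$ linear forms of a Cayley partition with $m$ maximal. Complete them to a basis of the dual of $\Q^n$ whose last $n-m-d$ members vanish on $A_I$. Multiplying this basis by a common denominator $e$ gives an isogeny onto $\TT$, under which $h_I$ becomes
\[
\sum_{i=1}^mu_i^e\,g_i(v),\qquad u\in(\C^*)^m,\quad v\in(\C^*)^d,
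\]
with Laurent polynomials $g_i$. It suffices to treat the zero set of this polynomial. For $J\subset\{1,\dots,m\}$, let $V_J$ be the set of $v$ such that $g_i(v)\neq0$ exactly for $i\in J$. Let $\widetilde V_J\to V_J$ be the Galois cover given by $r_i^e=g_i(v)$ for $i\in J$. Over $\widetilde V_J$ we use the coordinates $u_i'=r_iu_i$. The zero set becomes the product of $\widetilde V_J$, the cone $\{\sum_{i\in J}u_i'^{\,e}=0\}$ and a torus. Since $\dim\widetilde V_J\leq d$, this product has width at most $d$.
\end{proof}

By a \emph{variation} we mean a finite direct sum of polarizable variations of rational Hodge structure which admit a lattice. For a variation $\VV$ on $C$ and $P\in\overline C$, we write $\psi_P\VV$ for the limit mixed Hodge structure of Schmid \cite{Sc}, taken after making the local monodromy unipotent. The functor $\psi_P$ is exact, commutes with tensor products and duals, and preserves the ranks of the Hodge filtration.

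\begin{prop}\label{prop:limit}
Let $A$ be homogeneous, and let $P$ be admissible of depth at most $D$. Consider
\[
\pi:Z=\{(y,x)\in\TT\times C\mid h(y;\varphi(x))=0\}\longrightarrow C
\]
and, after shrinking $C$, the variation $\VV=\bigoplus_j\gr^WR^j\pi_!\Q$. Then $\psi_P\VV$ has width at most $D$.
\end{prop}

\begin{proof}
We may assume that $h$ is not a monomial. Dividing $h$ by a monomial and changing coordinates, we write $Z=Z'\times(\C^*)^l$, where $Z'$ is a hypersurface in a torus with full-dimensional Newton polytope. It suffices to treat $Z'$. Its nonempty initial degenerations at $P$ are the varieties $Z_I'$ with $Z_I=Z_I'\times(\C^*)^l$ and $I\in S(\omega)$. They have width at most $D$ by Lemma \ref{lem:cell}. They are smooth because $P$ is admissible, that is, $Z'$ is sch\"on.

By \cite[Theorem 1.2]{KS}, the motivic nearby fibre of a sch\"on variety is the sum, with signs, of its initial degenerations at the bounded cells of its tropical variety. The Hodge realization of the motivic nearby fibre is $\sum_j(-1)^j[H^j]$, where $H^j$ is the limit mixed Hodge structure on $H^j_c$ of the fibres (see \cite{DS}). Thus $\sum_j(-1)^j[H^j]$ is an integral combination of classes of width at most $D$.

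Let $r$ be the dimension of the fibres. A general fibre is smooth and affine, so $H^j=0$ for $j<r$. It is nondegenerate by Lemma \ref{lem:perm}(3), so $H^j$ is of Tate type for $j>r$, by the Lefschetz theorem \cite[Proposition 3.9]{DK}. Hence $[H^r]$ is also a combination of classes of width at most $D$. The Grothendieck group of pairs is free on the simple objects, so $H^r$ has width at most $D$.
\end{proof}

\subsection{Composition factors}\label{subsec:comp}

For resonant $c$, the system $M_A(c)$ need not be a Gauss--Manin system. We only need its composition factors. Let $O$ be a torus, $L$ a rank one connection of finite order on $O$, and $g$ a regular function on $O\times C$. We write $H^*(O,L\otimes e^g)$ for the relative de Rham cohomology, regarded as a differential module over $\C(C)$, and similarly for subvarieties.

\begin{lem}\label{lem:comp}
Let $A$ be arbitrary and let $\varphi:C\to X_A$ be a morphism. Every composition factor of $\varphi^*M_A(c)$ over $\C(C)$ is a composition factor of some $H^*(O_F,L\otimes e^{h_F(\cdot\,;\varphi)})$. Here $F$ is a face of the cone $\R_{\geq0}A$, the torus $O_F$ has character lattice $\Z A_F$, and $L$ has finite order.
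\end{lem}

\begin{proof}
Let $\check M_A(c)$ be the inverse Fourier transform of $M_A(c)$. It is supported on the affine toric variety defined by the toric ideal $I_A$, whose orbits are the $O_F$. It is $\Z^n$-graded, and the Euler vector fields act on each graded piece by scalars in $\frac1e\Z$, where $ec\in\Z^n$. So it is an equivariant $D$-module for $\TT$ acting through $y\mapsto y^e$. There are finitely many orbits, and the stabilizers have finite abelian component groups. By \cite[Theorem 11.6.1]{HTT}, each simple subquotient of $\check M_A(c)$ is the minimal extension of a rank one connection $L$ of finite order on some $O_F$. It is therefore a submodule of $\iota_+L$, where $\iota:O_F\to\C^N$ is the inclusion.

Any simple subquotient of $\iota_+L$ is equivariant and supported on the toric variety. It contains an eigenvector of the Euler vector fields killed by $I_A$, so it is a quotient of some $\check M_A(c')$. It follows that the Fourier transform of $\iota_+L$ is a connection on $X_A$. This transform is the direct image of $L\otimes e^{h_F}$ under $O_F\times\C^N\to\C^N$. The lemma follows from base change and the exactness of $\varphi^*$ on connections.
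\end{proof}

\begin{prop}\label{prop:gkz}
Let $A$ be homogeneous, and let $P$ be admissible of depth at most $D$. Then $\varphi^*M_A(c)$ has regular singularities. After shrinking $C$, there is a variation $\VV$, with $\psi_P\VV$ of width at most $D$, such that every constituent of the local system of $\varphi^*M_A(c)$ is a constituent of $\VV_\C$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:perm}(3) and \ref{lem:comp}, it suffices to treat $H^*(O_F,L\otimes e^{h_F})$. The empty face gives the trivial module. For the other faces put $Z_i=\{h_F=i\}$ for $i=0,1$. These are smooth over $C$. By the Gysin sequence, the composition factors in question are among those of
\[
H^*(Z_0,L)\qquad\text{and}\qquad H^*(O_F\setminus Z_0,L\otimes e^{h_F}).
\]
Homogeneity gives a cocharacter of $O_F$ for which $h_F$ has degree one. It identifies $O_F\setminus Z_0$ with $\C^*\times Z_1$, so that $h_F$ becomes the first coordinate. By the K\"unneth formula, the second module is the tensor product of a trivial module with $H^*(Z_1,L)$.

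If $L$ has order $e$, then $H^*(Z_i,L)$ is a summand of the Gauss--Manin connection of $\{h_F(y^e)=i\}$. This connection is regular, and its solutions are given by cohomology with compact supports. Now apply Proposition \ref{prop:limit} to $h_F(y^e)$ and to $y_0(h_F(y^e)-1)$, as Lemma \ref{lem:perm} permits.
\end{proof}

\section{Galois conjugates and Siegel's problem}\label{sec:3}

\subsection{The Hodge length of a conjugate}\label{subsec:length}

We recall Deligne's results \cite[1.11--1.13]{De}. The local system of a polarizable complex variation of Hodge structure on a smooth quasi-projective variety is semisimple. Each constituent $\WW$ carries such a variation, unique up to a shift of the indices, and the isotypic decomposition $\bigoplus\WW\otimes U_\WW$ is a decomposition of variations, with constant Hodge structures $U_\WW$.

The \emph{Hodge length} $\ell(\WW)$ is the difference between the largest and the smallest $p$ for which the Hodge number $h^p(\WW)$ is nonzero. It vanishes if and only if $\WW$ is unitary. It is unchanged by duality and by any pull-back which preserves irreducibility. If $(r,s)$ is the signature of the invariant Hermitian form of $\WW$, then $|r-s|=|\sum_p(-1)^ph^p(\WW)|$. A constituent $\WW$ of a variation is defined over $\Qb$, and its conjugates $\WW^\sigma$ are again constituents.

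\begin{prop}\label{prop:length}
Let $\VV$ be a variation on $C$ such that $\psi_P\VV$ has width at most $D$ for some $P\in\overline C$. Let $\WW$ be a constituent of $\VV_{\Qb}$ and let $\sigma\in\Sigma$. Then $|\ell(\WW)-\ell(\WW^\sigma)|\leq2D$. If $D=0$, the signatures of $\WW$ and $\WW^\sigma$ agree up to order.
\end{prop}

\begin{proof}
We first get rid of the multiplicity spaces $U_\WW$. By the theorem of the fixed part, the flat endomorphisms of $\VV$ form a constant subvariation of $\End\VV$. Their commutant $\BB\subset\End\VV$ is therefore a subvariation. By Deligne's results,
\[
\BB_\C=\bigoplus_{\WW'}\End\WW'
\]
as complex variations, where each constituent $\WW'$ of $\VV_\C$ occurs once. The centre $\mathfrak z$ of $\BB$ is a product of number fields and consists of flat sections of type $(0,0)$.

Let $K$ be the factor of $\mathfrak z\otimes\Qab$ which acts nontrivially on $\WW$, and let $\BB'$ be the corresponding factor of $\BB\otimes\Qab$. The group $\Sigma$ permutes the $\Qab$-embeddings $\tau:K\to\C$ transitively. The eigenspaces $\BB'_\tau$ are thus the variations $\End\WW^\sigma$ with $\sigma\in\Sigma$.

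Let $V$ be the summand of $\gr^W\psi_P\BB\otimes\Qab$ corresponding to $\BB'$. It is a subobject of the pair attached to $\End(\psi_P\VV)$, so its width is at most $2D$. The field $K$ acts on it. The multiplicity of the eigenvalue $p$ of $Y$ on $V_\tau$ is $h^p(\BB'_\tau)$, and the largest $p$ with $h^p(\End\WW^\sigma)\neq0$ is $\ell(\WW^\sigma)$. Lemma \ref{lem:field} now gives the inequality. If $D=0$, it also shows that
\[
\sum_p(-1)^ph^p(\End\WW^\sigma)=\Bigl(\sum_p(-1)^ph^p(\WW^\sigma)\Bigr)^2
\]
is independent of $\sigma$.
\end{proof}

Combining Propositions \ref{prop:gkz} and \ref{prop:length}, we obtain the constraint announced in the introduction.

\begin{thm}\label{thm:mono}
Let $A$ be homogeneous, let $c\in\Q^n$, and let $\varphi$ have depth at most $D$. Every constituent $\WW$ of the local system of $\varphi^*M_A(c)$ is defined over $\Qb$ and satisfies
\[
|\ell(\WW)-\ell(\WW^\sigma)|\leq2D\qquad(\sigma\in\Sigma).
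\]
If $D=0$, the signature of $\WW^\sigma$ is independent of $\sigma\in\Sigma$, up to order.
\end{thm}

\subsection{Construction of a local system with distant conjugates}\label{subsec:constr}

Let $\theta$ be a root of $\theta^3-4\theta+1$. This polynomial is irreducible and has discriminant $229$, so $\Q(\theta)$ is a totally real cubic field which is not Galois over $\Q$. Hence there is $\sigma\in\Sigma$ with $\sigma(\theta)\neq\theta$, and we fix one.

Take the quaternion algebra over $\Q(\theta)$ ramified exactly at the two real places other than the given one. Let $X$ be the quotient of the upper half plane by a torsion-free congruence subgroup of its group of elements of norm one. It is a compact curve of genus $g\geq2$, defined over $\Qb$. The inclusion of the subgroup in $\mathrm{SL}_2(\R)$ defines a local system $\UU$ with Zariski dense monodromy. It carries a real variation of weight one whose Hodge line bundle has square $\Omega_X^1$. Its two other conjugates $\UU'$ and $\UU''$ are unitary, and $\UU^\sigma$ is one of them. If the subgroup is small enough, Mumford's construction \cite[\S4]{Mu} gives an abelian scheme $\mathcal A\to X$, defined over $\Qb$, whose first cohomology is $\UU\otimes\UU'\otimes\UU''$.

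Fix an even integer $s\geq2$ and put $\bS=\mathrm{Sym}^s\UU$. The tensor square of $\UU\otimes\UU'\otimes\UU''$ contains $\mathrm{Sym}^2\UU$. So $\bS$ is a summand of the cohomology of a fibre power of $\mathcal A$.

The lengths of $\bS$ and $\bS^\sigma$ differ by $s$, but this is not visible in the adjoint representation of their monodromy group $\mathrm{SL}_2$. We enlarge the group by an integral transform. Fix $o\in X(\Qb)$ and an integer $m\geq2g+3$ prime to $3$. Put $X^\circ=X\setminus\{o\}$ and $\Lambda=H^0(X,\mathcal O(mo))$. By Riemann--Roch, evaluation of $\Lambda$ at any four distinct points of $X^\circ$ is surjective. Let $\Lambda^\circ\subset\Lambda$ be the open set of functions with $m$ simple zeros. For $f\in\Lambda^\circ$, let $Y_f\to X$ be the smooth projective triple cover $y^3=f$. It is totally ramified at $o$ and at the zeros of $f$. For a nontrivial character $\chi$ of the covering group, we obtain a local system $\WW$ on $\Lambda^\circ$ with stalks
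\begin{equation}\label{eqn:W}
\WW_f=H^1(Y_f,\bS)_\chi=H^1_c\bigl(X^\circ\setminus f^{-1}(0),\ \bS\otimes f^*L_\chi\bigr).
\end{equation}
Here $L_\chi$ is the corresponding local system of order three on $\C^*$.

\begin{prop}\label{prop:W}
The local system $\WW$ is a summand of the cohomology of a smooth projective family defined over $\Qb$. The Zariski closure of its monodromy group contains $\mathrm{SL}(\WW_f)$. Moreover $\ell(\WW)=s+1$ and $\ell(\WW^\sigma)\leq1$.
\end{prop}

\begin{proof}
The first assertion follows from the degeneration of the Leray spectral sequence for the pull-back to $Y_f$ of a fibre power of $\mathcal A$.

Next we compute Hodge types, using Deligne's theory of cohomology with coefficients (\cite[\S2]{Zu}). The spaces $H^1(Y_f,\bS)$ form a real variation of weight $s+1$, with types $0\leq p\leq s+1$. The part of type $(s+1,0)$ is $H^0(Y_f,\Omega^1_{Y_f}\otimes(\Omega_X^1)^{\otimes s/2})$. Each of its eigenspaces is the space of sections on $X$ of $(\Omega_X^1)^{\otimes(1+s/2)}\otimes\mathcal L$, with $\deg\mathcal L\geq0$, and is nonzero by Riemann--Roch. Complex conjugation exchanges $\chi$ and $\overline\chi$, so both $p=s+1$ and $p=0$ occur in $\WW$. On the other hand, $\sigma$ fixes $\chi$, so $\WW^\sigma_f=H^1(Y_f,\bS^\sigma)_\chi$. Since $\bS^\sigma$ is unitary, $\WW^\sigma$ carries a variation with $p\in\{0,1\}$. This proves the assertions on lengths, once we know that $\WW$ is irreducible.

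Put $r=\dim\Lambda$. We claim that
\begin{equation}\label{eqn:moment}
\dim H^{2r}_c\bigl(\Lambda^\circ,\WW^{\otimes2}\otimes(\WW^\vee)^{\otimes2}\bigr)\leq2.
\end{equation}
Consider
\[
\mathcal X=\{(x_1,\dots,x_4,f)\in(X^\circ)^4\times\Lambda\mid f(x_i)\neq0\text{ for all }i\}.
\]
Let $\mathcal F$ be the tensor product of $\bS\otimes f^*L_\chi$ at $x_1,x_2$ and of its dual at $x_3,x_4$. For every $f\in\Lambda$, the cohomology with compact supports of $\bS\otimes f^*L_\chi$ on $X^\circ\setminus f^{-1}(0)$ is concentrated in degree one. Indeed, this curve is affine or empty, and the local system is irreducible of rank greater than one. Hence the direct image with compact supports of $\mathcal F$ on $\Lambda$ is concentrated in degree four. On $\Lambda^\circ$ it is the local system in (\ref{eqn:moment}). Since $\dim(\Lambda\setminus\Lambda^\circ)<r$, the space in (\ref{eqn:moment}) is $H_c^{2r+4}(\mathcal X,\mathcal F)$.

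Stratify $\mathcal X$ by the partition of $\{1,2,3,4\}$ which records the coincidences among the $x_i$. If the partition has $b$ blocks, the fibres of the stratum over $(X^\circ)^4$ are $\C^{r-b}\times(\C^*)^b$. On the factor $\C^*$ of a block $B$, the local system is $L_\chi^{\otimes e_B}$, where
\[
e_B=|B\cap\{1,2\}|-|B\cap\{3,4\}|\in[-2,2].
\]
So the stratum has no cohomology unless every $e_B$ is zero. The partition with one block gives a stratum of dimension $r+1$, which does not contribute in degree $2r+4$. There remain $\{1,3\}\{2,4\}$ and $\{1,4\}\{2,3\}$. Each gives an irreducible stratum of dimension $r+2$, on which $\mathcal F$ is the pull-back of $\End\bS\boxtimes\End\bS$. Its fundamental group maps onto $\pi_1(X)^2$, so its top cohomology has dimension one. This proves (\ref{eqn:moment}).

By duality, (\ref{eqn:moment}) says that the semisimple local system $\End\WW=\C\oplus\ad\WW$ has at most two independent endomorphisms. Here $\ad\WW$ is the part of trace zero. Hence $\ad\WW$ is irreducible and nontrivial, and $\WW$ is irreducible. The Lie algebra of the monodromy group, taken modulo scalars, is a subrepresentation of $\ad\WW$. Suppose it is zero. The monodromy group is then finite modulo scalars. It preserves a nondegenerate Hermitian form, so it is relatively compact. This contradicts $\ell(\WW)=s+1$. Therefore the Zariski closure contains $\mathrm{SL}(\WW_f)$.
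\end{proof}

By Zariski's theorem, $\WW$ has the same monodromy group on a general line in $\Lambda$. Choose such a line over $\Qb$, with a coordinate $x$ such that $x=0$ lies in $\Lambda^\circ$. We write $\WW_s$ for the restriction of $\WW$ to this line and $N_s$ for the regular connection whose local system is $\WW_s$. It is an irreducible summand of a Gauss--Manin connection over $\Qb(x)$. By Andr\'e's theorem \cite[Introduction, Theorem B]{An1}, its solutions in $\Qb[[x]]$ are $G$-functions.

\subsection{Proof of the main theorem}\label{subsec:G}

A tuple $\varphi$ of nonzero algebraic functions of $x$ defines a morphism from a curve to $(\C^*)^N$. Let $\KK_D$ be the compositum, over $\overline{\C(x)}$, of the Picard--Vessiot fields of all the modules $\varphi^*M_A(c)$ with $A$ homogeneous of any size, $c$ rational, and $\varphi$ of depth at most $D$. It contains all branches of all the functions $f(\varphi(x))$, where $f$ solves $M_A(c)$, together with their derivatives. A function is \emph{Liouvillian over} $\KK_D$ if it lies in a field obtained from $\KK_D$ by successively adjoining algebraic elements, integrals and exponentials of integrals, without new constants.

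\begin{lem}\label{lem:goursat}
Let $N$ be a regular connection of rank $r\geq2$ over a finite extension of $\C(x)$. Suppose that its local system $\WW$ is defined over $\Qb$, that all its conjugates carry polarizable complex variations, and that the Zariski closure of its monodromy group contains $\mathrm{SL}_r$. If a nonzero solution of $N$ is Liouvillian over $\KK_D$, then $|\ell(\WW)-\ell(\WW^\sigma)|\leq2D$ for all $\sigma\in\Sigma$.
\end{lem}

\begin{proof}
We work over $\overline{\C(x)}$, so that differential Galois groups are connected. The group of $N$ is $\mathrm{SL}_r$ or $\mathrm{GL}_r$. The solution is Liouvillian over the Picard--Vessiot field $K$ of a finite sum $M=\bigoplus M_i$ of the modules defining $\KK_D$. The Galois group $H$ of $N$ over $K$ is a normal subgroup of the group of $N$.

Suppose that $H\supset\mathrm{SL}_r$. Then $N$ is irreducible over $K$. An irreducible equation with a nonzero Liouvillian solution has a Galois group with solvable identity component (\cite[\S1.5]{PS}), which is a contradiction. So $H$ consists of scalars, and $\ad N$ is trivial over $K$. We obtain a surjection from the Galois group of $M$ onto $\mathrm{PGL}_r$.

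This surjection kills the unipotent radical. It therefore factors through the reductive Galois group $G$ of the semisimplification $\bigoplus M_i^{\mathrm{ss}}$. Let $\mathfrak s$ be the simple ideal of $\operatorname{Lie}G$ which maps isomorphically onto $\mathfrak{sl}_r$. It acts nontrivially, hence faithfully, on some $M_i^{\mathrm{ss}}$. This gives a $G$-equivariant embedding $\mathfrak s\subset\End M_i^{\mathrm{ss}}$. Thus $\ad N$ is a composition factor of $\End M_i$.

Choose a curve over which this relation is defined, and take $\VV$ and $P$ for $M_i$ as in Proposition \ref{prop:gkz}. On this curve, $\ad\WW$ is an irreducible constituent of $\End\VV_{\Qb}$, and $\psi_P\End\VV$ has width at most $2D$. Proposition \ref{prop:length} gives $|\ell(\ad\WW)-\ell(\ad\WW^\sigma)|\leq4D$. Since $\ell(\ad\WW^\sigma)=2\ell(\WW^\sigma)$ for every $\sigma$, the lemma follows.
\end{proof}

\begin{thm}\label{thm:main}
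For every $D\geq0$ there is a $G$-function in $\Q[[x]]$ which is not Liouvillian over $\KK_D$. In particular, it is transcendental over the field generated by all solutions of homogeneous GKZ systems with rational parameters, in any number of variables, under all algebraic substitutions of depth at most $D$.
\end{thm}

\begin{proof}
Take $s=2D+2$. By Proposition \ref{prop:W}, we have $\ell(\WW_s)-\ell(\WW_s^\sigma)\geq2D+2$. By Lemma \ref{lem:goursat}, no nonzero solution of $N_s$ is Liouvillian over $\KK_D$. A nonzero solution in $\Qb[[x]]$ is a $G$-function. It is a $\Qb$-linear combination of $G$-functions with rational coefficients, and at least one of these is not Liouvillian over $\KK_D$.
\end{proof}

For $\Gamma$-series, equations of order two already suffice.

\begin{cor}\label{cor:fuchs}
Consider an arithmetic Fuchsian group whose invariant trace field is not abelian over $\Q$. No nonzero solution of its uniformizing differential equation is Liouvillian over $\KK_0$.
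\end{cor}

\begin{proof}
On a finite cover, and up to an algebraic factor, the equation has the local system $\UU$ defined by a torsion-free group of quaternions of norm one. We have $\ell(\UU)=1$. Some $\sigma\in\Sigma$ is not the identity on the trace field, and then $\UU^\sigma$ is unitary. Apply Lemma \ref{lem:goursat} with $D=0$.
\end{proof}

In particular, the $G$-functions of order two which \cite[\S1.2]{FLQ} obtains from rational Shimura curves over non-abelian fields cannot be expressed through $\Gamma$-series along curves of depth $0$, in any number of variables.

\begin{exa}\label{exa:FD}
We show that the depth matters even for classical functions. Consider Lauricella's $F_D$ in five variables, with eight exponents equal to $1/4$. By Deligne and Mostow \cite{DM}, its monodromy preserves a Hermitian form of signature $(5,1)$ on a vector space $V$ over $\Q(\sqrt{-1})$. The projective monodromy group is an arithmetic lattice, and the configuration space $M_{0,8}$ is Zariski open in the quotient of the $5$-ball by this lattice.

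Exactly one conjugate of $\theta$ is negative. For rational $q>0$, the trace to $\Q(\sqrt{-1})$ of the form $q|w_1|^2+\theta|w_2|^2$ on $\Q(\theta,\sqrt{-1})^2$ has signature $(5,1)$, and its determinant is $-q$ modulo squares. Hermitian forms over $\Q(\sqrt{-1})$ are classified by signature and determinant modulo norms, so for suitable $q$ this space is isometric to $V$. The special unitary group of the binary form then defines a compact Shimura curve in the ball quotient. Rational points are dense in the unitary group of $V$, so we may assume that this curve meets $M_{0,8}$.

On a finite cover of the curve, the local system of $F_D$ is a sum of three local systems of rank two, which $\Sigma$ permutes transitively. One has signature $(1,1)$ and the other two are definite. By Example \ref{exa:depth}(3), their solutions lie in $\KK_1$. By Lemma \ref{lem:goursat}, the nonzero ones are not Liouvillian over $\KK_0$. Thus this restriction of $F_D$ cannot be rewritten in terms of any GKZ functions along curves of depth $0$.
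\end{exa}

\subsection{Confluent systems and $E$-functions}\label{subsec:E}

We no longer assume that $A$ is homogeneous. We call $A$ \emph{simplicial at infinity} if, for every linear form whose maximum on the columns is positive, the columns attaining the maximum are linearly independent. Equivalently, the columns on each face of $\Delta_A$ not containing the origin are independent. In this case $X_A=(\C^*)^N$. The property passes to block diagonal sums. It also passes to $A_F$ for each face $F$ of $\R_{\geq0}A$, by the argument of Lemma \ref{lem:perm}(1).

Let $\KK_E$ be the differential field generated over $\C(x)$ by the functions $x^ae^{bx}$ with $a\in\Q$ and $b\in\C$, and by all the functions $f(\lambda_1x,\dots,\lambda_Nx)$. Here $A$ is simplicial at infinity, $c$ is rational, $\lambda\in(\C^*)^N$, and $f$ is any solution of $M_A(c)$. A non-homogeneous matrix whose kernel has rank one is simplicial at infinity, and so is $(1\ 2\ 4)$. Hence $\KK_E$ contains the hypergeometric $E$-functions and the function of \cite{FJ}.

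\begin{thm}\label{thm:E}
There is an $E$-function which does not belong to $\KK_E$.
\end{thm}

\begin{proof}
Call a simple differential module over $\C(x)$ \emph{toric} if it is a composition factor of
\begin{equation}\label{eqn:toric}
H^*\bigl(O,L\otimes e^{x(h+b)}\bigr),
\end{equation}
where $O$ is a torus, $L$ has finite order, $b\in\C$, and $h$ is a Laurent polynomial whose matrix of exponents is simplicial at infinity. The module of $x^ae^{bx}$ is toric, with $h=y$. By Lemma \ref{lem:comp}, the other modules defining $\KK_E$ have toric composition factors. By the K\"unneth formula, so does a tensor product of toric modules.

The module (\ref{eqn:toric}) is the generic fibre of the Fourier transform of the direct image $(h+b)_+L$, which is regular holonomic with quasi-unipotent monodromy. It is therefore a connection on $\C^*$, regular with rational exponents at $0$ and of slopes at most one at infinity (\cite{Ma}). So the determinant of a toric module $M$ is the module of some $x^ae^{bx}$ with $a\in\Q$. As $M^\vee\simeq\bigwedge^{\rank M-1}M\otimes(\det M)^{-1}$, the dual of $M$ is toric. Consequently, every simple module with a nonzero solution in $\KK_E$ is toric.

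Now take the connection $N_2$ of \S\ref{subsec:constr}, and write $u$ for its variable. Let $\mathcal N$ be its minimal extension to the $u$-line. The Fourier transform of $\mathcal N$ is simple and is not supported at a point. Its generic fibre $\mathcal E$ is thus a nonzero simple module, defined over $\Qb(x)$. The solutions of $\mathcal E$ are annihilated by the Fourier transform of a $G$-operator. By Andr\'e's theorem \cite[Th\'eor\`eme 4.3]{An2} (see also \cite[\S1]{FJ}), $\mathcal E$ has a nonzero solution $x^ag(x)$, where $a\in\Q$ and $g$ is an $E$-function.

Suppose that $g\in\KK_E$. Then $\mathcal E$ is toric. A simple holonomic module with nonzero generic fibre is determined by that fibre. Inverting the Fourier transform, we see that $\mathcal N$ is a composition factor of a cohomology module of some $(h+b)_+L$. If $L$ has order $e$, it follows that $\WW_2$ is a constituent of the cohomology with compact supports of the family
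\[
y_0\bigl(h(y^e)+b-u\bigr)=0
\]
over the $u$-line.

The matrix of this polynomial is homogeneous. At $u=\infty$, the coefficient of $y_0$ has order $-1$ and the other coefficients have order $0$. Let the linear form $(\nu_0,\nu)$ define a cell. Then $\nu_0\leq-1$, and the exponents of $h(y^e)$ in the cell, if there are any, are those where $\nu$ attains its maximum $-\nu_0>0$. They are linearly independent. The columns of the cell are then independent too, whether or not the cell contains the exponent of $y_0$. So $u=\infty$ is admissible of depth $0$. Propositions \ref{prop:limit} and \ref{prop:length} give $\ell(\WW_2)=\ell(\WW_2^\sigma)$, which contradicts Proposition \ref{prop:W}.
\end{proof}

\end{document}
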